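# Courant's nodal theorem and convexity of level sets fail for the fractional Laplacian on convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $s\in(0,1)$ and $N\ge3$, the second Dirichlet eigenfunction of $(-\Delta)^s$ on a smooth, uniformly convex domain in $\mathbb R^N$ can have arbitrarily many nodal domains. In the plane, Courant's bound fails on convex domains, and no bound holds on simply connected ones. We also show that the ground state of an ellipsoid can have a non-convex superlevel set, for all $s$ when $N\ge3$ and for $s\ge\frac12$ when $N=2$. In these ranges, Kulczycki's problem on power concavity of the ground state therefore has a negative answer. The main tool is an asymptotic formula for eigenfunctions of thin domains away from their thickest part.

## 1. Introduction

Let $0<s<1$ and let $\Omega\subset\mathbb R^N$ be a bounded connected open set. We consider

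$$(-\Delta)^su=\lambda u\ \text{ in }\Omega,\qquad u=0\ \text{ in }\mathbb R^N\setminus\Omega,$$

with eigenvalues $\lambda_1<\lambda_2\le\cdots$. The *ground state* is the positive first eigenfunction. A *nodal domain* of $u$ is a connected component of $\{u\ne0\}$.

The gradient estimates of Fall and Jarohs [FJ], together with the Hopf lemma, show that the ground state of a $C^{1,1}$ domain is monotone in the normal direction near the boundary. This describes its level sets close to $\partial\Omega$. We study the global geometry of level sets and nodal sets.

For the Laplacian there are two basic theorems. By Courant's theorem, a second eigenfunction has exactly two nodal domains. By the theorem of Brascamp and Lieb [BL], the ground state of a convex domain is log-concave, and so has convex superlevel sets.

### Previous results

**Nodal domains.** Courant's argument applies to the extension of an eigenfunction to $\mathbb R^{N+1}_+$; see Bañuelos and Kulczycki [BK]. This bounds the number of sign changes in one dimension and for radial functions [BK, FL, FLS]. In a ball, second eigenfunctions are antisymmetric [DKK, FFTW, BBDG].

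For general domains, the Courant property has been open even for second eigenfunctions, as noted in [BBDG]. The closest negative result I know is that of Andrews and Chen [AC]. They add a multi-well potential to $(-\Delta)^{1/2}$ on an interval and obtain a second eigenfunction with two sign changes.

**Level sets.** A positive function $u$ is *$p$-concave* if $u^p/p$ is concave. For $p=0$ this means that $\log u$ is concave, and for $p=-\infty$ that all superlevel sets are convex. The property weakens as $p$ decreases.

Bañuelos, Kulczycki and Méndez-Hernández [BKM] asked whether the ground state of a convex domain is log-concave. Kulczycki [Ku, Section 7] posed the broader problem of finding $p=p(N,s)\in[-\infty,1]$ such that the ground state of every bounded convex domain is $p$-concave.

De Nitti, Fernández-Real, Grube and Prasad [DFGP] recently proved log-concavity in balls and disproved it in thin ellipsoids. Their obstruction is polynomial decay, which is compatible with $p$-concavity for negative $p$ and with convex level sets. For the torsion function the answer is positive: it is $\frac1{2s}$-concave on every bounded convex domain [Ku, LSZ].

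### New results

**Theorem 1.** *Let $0<s<1$ and $J\in\mathbb N$.*

*(a) If $N\ge3$, there is a bounded, smooth, uniformly convex domain in $\mathbb R^N$ for which $\lambda_2$ is simple and its eigenfunction has at least $J$ nodal domains.*

*(b) There is a bounded, smooth, uniformly convex domain in $\mathbb R^2$ for which $\lambda_2$ is simple and its eigenfunction has at least three nodal domains.*

*(c) There is a bounded, simply connected Lipschitz domain in $\mathbb R^2$ with a second eigenfunction that has at least $J$ nodal domains.*

**Theorem 2.** *Let $K>1$, and suppose that either*

*(a) $N\ge3$ and $0<s<1$, or*

*(b) $N=2$ and $\frac12\le s<1$.*

*Then there is an ellipsoid with ground state $u$, two points $X_0,X_1$ in it, and a point $X\in[X_0,X_1]$ such that*

$$K\,u(X)<\min\{u(X_0),u(X_1)\}.$$

*In particular, $u$ is not $p$-concave for any $p\ge-\infty$. In case (b), every sufficiently eccentric ellipse has this property.*

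*(c) If $N=2$, $0<s<1$ and $p>-1/(1-s)$, there is a convex polygon whose ground state is not $p$-concave.*

Two planar questions are not settled here. I do not know whether superlevel sets can be non-convex when $s<\frac12$, or whether a convex planar domain can have a second eigenfunction with more than three nodal domains.

### The mechanism

A low eigenfunction of a thin convex domain concentrates where the domain is thickest. Elsewhere it is, to leading order, an explicit positive transverse profile times the potential of the concentrated part for the kernel $|x|^{-N-2s}$ (Theorem 3.1). Compare the two-sided estimates of Kaleta and Kulczycki [KK] for ground states of fractional Schrödinger operators. Here we need exact asymptotics for sign-changing functions, and their sign up to the boundary.

For the second eigenfunction, we arrange that this potential is that of a dipole plus a small monopole. Its zero set is then close to a sphere, and a convex set can protrude from a sphere in arbitrarily many places.

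## 2. Barriers in a slab

Write $N=d+1$, $X=(x,y)\in\mathbb R^d\times\mathbb R$ and $\beta=N+2s$. Let $A=(-\Delta)^s$, with kernel $k(X)=c_{N,s}|X|^{-\beta}$. On functions of $y$ alone, $A$ acts as the one-dimensional fractional Laplacian $A_1$. Constants $c,C$, and those implicit in $\asymp$, depend only on $N$ and $s$ unless other data have been fixed.

The Dirichlet operator is defined by the form

$$\mathcal E(u)=\iint(|\kappa|^2+\eta^2)^s|\hat u(\kappa,\eta)|^2\,d\kappa\,d\eta$$

on the functions in $H^s(\mathbb R^N)$ that vanish a.e. outside $\Omega$. We use the following standard facts [B+, FR].

- On a bounded Lipschitz domain, eigenfunctions are continuous in $\mathbb R^N$ and smooth in $\Omega$, and they satisfy the equation pointwise.
- The Dirichlet heat kernel is dominated by the free one. Hence an eigenfunction satisfies
$$|u(X)|\le Ce^{\lambda}\int |u(Y)|(1+|X-Y|)^{-\beta}\,dY.\tag{2.1}$$
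- Let $\Lambda$, $\varphi$ and $\mathcal G$ be the first eigenvalue, the $L^2$-normalized ground state and the Green operator of $A_1$ on $(-1,1)$. Then $\varphi$ is even and $\varphi\asymp\mathcal G1=c(1-y^2)_+^s$.

For $a>0$ and $0\le\lambda<\Lambda a^{-2s}$, let $R_{a,\lambda}$ solve

$$(A_1-\lambda)R_{a,\lambda}=1\ \text{ in }(-a,a),\qquad R_{a,\lambda}=0\ \text{ elsewhere}.$$

We have $R_{a,\lambda}(y)=a^{2s}R_{1,\lambda a^{2s}}(y/a)$ and $R_{1,\lambda}=\sum_{j\ge0}\lambda^j\mathcal G^{j+1}1$. Since $\mathcal G$ preserves order and $\mathcal G\varphi=\varphi/\Lambda$, the function $R_{a,\lambda}(y)$ is continuous in $(a,\lambda,y)$ and

$$R_{a,\lambda}(y)\asymp\frac{(a^2-y^2)_+^s}{1-\lambda a^{2s}/\Lambda}.\tag{2.2}$$

It is smooth for $|y|<a$, by interior regularity.

**Lemma 2.1.** *Let $D\subset\{|y|<a\}$ be bounded and open, and let $0\le\lambda<\Lambda a^{-2s}$. Let $v$ be bounded on $\mathbb R^N$, continuous on $\overline D$ and $C^2$ in $D$. If $(A-\lambda)v\le0$ in $D$ and $v\le0$ outside $D$, then $v\le0$.*

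*Proof.* Let $Z=R_{a',\lambda}(y)$, with $a'$ slightly larger than $a$. Suppose $\theta=\max_{\overline D}v/Z>0$. Then $\theta Z-v$ is nonnegative on $\mathbb R^N$ and vanishes at a point of $D$. At that point $(A-\lambda)(\theta Z-v)\le0$. But $(A-\lambda)(\theta Z-v)\ge\theta$ in $D$, a contradiction. ∎

For $r\ge2$ put

$$\Psi(r)=\begin{cases}r^{-1-2s},&s<\frac12,\\ r^{-2}\log r,&s=\frac12,\\ r^{-2},&s>\frac12.\end{cases}$$

Fix a smooth $\chi_0:\mathbb R^d\to[0,1]$ with $\chi_0(0)=0$ and $\chi_0=1$ outside $B_1$.

**Lemma 2.2.** *Let $\chi(x)=\chi_0((x-x_0)/r)$ with $r\ge2$. Let $W:\mathbb R\to\mathbb R$ be bounded, supported in $[-2,2]$, and $C^2$ near $y$. Then*

$$|A(\chi W)(x,y)-\chi(x)A_1W(y)|\le C\|W\|_\infty\Psi(r).$$

*Proof.* The difference equals

$$\frac12\iint\big(2\chi(x)-\chi(x+t)-\chi(x-t)\big)W(y+z)\,k(t,z)\,dz\,dt.$$

The second difference is at most $C\min\{1,|t|^2/r^2\}$ in absolute value. Also

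$$\int|W(y+z)|k(t,z)\,dz\le C\|W\|_\infty\min\{|t|^{-d-2s},|t|^{-d-1-2s}\}.$$

Integrating in $t$ gives the claim. ∎

Let $u$ be an eigenfunction of a bounded Lipschitz domain $\Omega$, with eigenvalue $\lambda$. Given $x_0\in\mathbb R^d$ and $r\ge2$, put

$$Q_r=B_r(x_0)\times(-2,2),\qquad v=u\mathbf 1_{Q_{2r}},\qquad g(X)=\int_{\mathbb R^N\setminus Q_{2r}}u(Y)k(X-Y)\,dY.$$

Then

$$(A-\lambda)v=g\quad\text{in }\Omega\cap Q_r.\tag{2.3}$$

Below, bounds on $g$ always refer to the set $\Omega\cap Q_r$.

**Lemma 2.3.** *Let $0<a\le1$, $\lambda<\Lambda a^{-2s}$, $R=R_{a,\lambda}$ and $|y|<2$.*

*(i) Suppose $\Omega\cap Q_r\subset\{|y|<a\}$. Let $W=W(y)\ge0$ be continuous, supported in $[-2,2]$, and smooth in $(-a,a)$ with $(A_1-\lambda)W\ge0$ there. If $u\le W$ in $Q_{2r}$, then*

$$u(x_0,y)\le\big(\sup g+C\|W\|_\infty\Psi(r)\big)_+R(y).\tag{2.4}$$

*In particular,*

$$u(x_0,y)\le\Big(\sup g+C(1+\lambda\|R\|_\infty)\Psi(r)\sup_{Q_{2r}}|u|\Big)_+R(y).\tag{2.5}$$

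*(ii) Suppose $B_r(x_0)\times(-a,a)\subset\Omega$, $u\ge0$ in $Q_{2r}$, and $g\ge\gamma\ge0$. Then*

$$u(x_0,y)\ge\frac{\gamma R(y)}{1+C\|R\|_\infty\Psi(r)}.\tag{2.6}$$

*Proof.* (i) Let $\theta$ be the coefficient of $R$ in (2.4). By Lemma 2.2, $(A-\lambda)(\chi W+\theta R)\ge g$ in $\Omega\cap Q_r$. Outside this set, $v\le\chi W+\theta R$. Lemma 2.1 gives this inequality everywhere, and (2.4) follows because $\chi(x_0)=0$.

For (2.5), take a smooth $\zeta:\mathbb R\to[0,1]$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. In $(-a,a)$ we have $(A_1-\lambda)(\zeta+\lambda R)=A_1\zeta\ge0$. So we may use $W=(\zeta+\lambda R)\sup_{Q_{2r}}|u|$.

(ii) The function $(1-\chi)R$ vanishes outside $D=B_r(x_0)\times(-a,a)$. By Lemma 2.2,

$$(A-\lambda)\big((1-\chi)R\big)\le1+C\|R\|_\infty\Psi(r)\quad\text{in }D.$$

Multiply it by $\gamma/(1+C\|R\|_\infty\Psi(r))$ and compare with $v$ using Lemma 2.1. ∎

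When the bracket in (2.5) is negative, we obtain $u\le0$ on the whole cross-section, up to $\partial\Omega$. This is what will separate nodal domains.

## 3. Eigenfunctions away from the thickest part

A *lens* is a bounded convex open set of the form $\{(x,y):|y|<b(x)\}$, where $b:\mathbb R^d\to[0,1]$. We call $b$ its *profile*. It is concave on $\{b>0\}$.

**Theorem 3.1.** *Let $\Omega_n$ be lenses with profiles $b_n$. Let $\ell_n\to\infty$ and $h_n(\xi)=b_n(\ell_n\xi)$. Assume that the $h_n$ vanish outside a fixed ball, and that there is a nonempty compact set $S\subset\mathbb R^d$ with*

$$\limsup_{n\to\infty}\ \sup\{h_n(\xi):\operatorname{dist}(\xi,S)\ge\delta\}<1\quad\text{for every }\delta>0.$$

*Let $u_n$ be eigenfunctions of $\Omega_n$, bounded in $L^1$, with eigenvalues $\lambda^{(n)}\to\Lambda$. Assume that the images of the measures $u_n\,dX$ under $(x,y)\mapsto x/\ell_n$ converge weakly to a signed measure $\nu$.*

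*Then $\nu$ is supported in $S$. With*

$$G(\xi)=c_{N,s}\int|\xi-\xi'|^{-\beta}\,d\nu(\xi')\qquad(\xi\notin S),$$

*the following hold.*

*(a) If $\Sigma\subset\mathbb R^d\setminus S$ is compact and $\pm G>0$ on $\Sigma$, then $\pm u_n\ge0$ on $\ell_n\Sigma\times\mathbb R$ for large $n$.*

*(b) If $\xi\notin S$ and $h_n$ converges uniformly near $\xi$ to a positive continuous function $h$, then for every $y$,*

$$\ell_n^{\beta}\,u_n(\ell_n\xi,y)\longrightarrow G(\xi)\,R_{h(\xi),\Lambda}(y).$$

*Proof.* **Step 1: an a priori bound.** Let

$$M_n(\delta)=\sup\{|u_n(x,y)|:\operatorname{dist}(x/\ell_n,S)\ge\delta\}.$$

By (2.1), the $u_n$ are uniformly bounded. Apply (2.5) to $\pm u_n$ at any $x_0$ with $\operatorname{dist}(x_0/\ell_n,S)\ge\delta$, taking $r=\delta\ell_n/4$. For large $n$ we can use some $a=a(\delta)<1$, so that $\|R\|_\infty\le C_\delta$. Moreover $|g|\le Cr^{-\beta}\|u_n\|_1$ and $\Psi(r)\le C/r$. Therefore

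$$M_n(\delta)\le C_\delta\big(\ell_n^{-\beta}+\ell_n^{-1}M_n(\delta/2)\big).$$

Iterating $\lceil\beta\rceil$ times gives, for large $n$,

$$M_n(\delta)\le C_\delta\,\ell_n^{-\beta}.\tag{3.1}$$

Since $|\Omega_n|\le C\ell_n^d$ and $d<\beta$, the $L^1$ norm of $u_n$ on $\{\operatorname{dist}(x/\ell_n,S)\ge\delta\}$ tends to zero. So $\nu$ is supported in $S$.

**Step 2: the source term.** Let $\Sigma\subset\mathbb R^d\setminus S$ be compact and $0<4\rho<\operatorname{dist}(\Sigma,S)$. Take $x_0=\ell_n\xi$ with $\xi\in\Sigma$, and $r=\rho\ell_n$. We claim that

$$\ell_n^\beta g(x,y)-G(x/\ell_n)\to0,\tag{3.2}$$

uniformly for $\xi\in\Sigma$ and $(x,y)\in\Omega_n\cap Q_r$.

To see this, split $u_n$ using a continuous cutoff in $x/\ell_n$ that equals $1$ near $S$ and is supported within distance $\rho$ of $S$. The outer part has $L^1$ norm $o(1)$, so it contributes $o(1)\rho^{-\beta}$. On the inner part, the rescaled kernels are

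$$c_{N,s}\big(|x/\ell_n-\xi'|^2+O(\ell_n^{-2})\big)^{-\beta/2},\qquad |x/\ell_n-\xi'|\ge\rho .$$

Up to a uniform error $o(1)$, they form a bounded equicontinuous family of functions of $\xi'$. Weak convergence now gives (3.2).

**Step 3: conclusion.** Let $a<1$ bound $h_n$ on $B_\rho(\xi)$ for all large $n$. By (2.5), (3.1) and (3.2),

$$\pm\ell_n^\beta u_n(\ell_n\xi,y)\le\Big(\sup_{B_\rho(\xi)}(\pm G)+o(1)\Big)_+R_{a,\lambda^{(n)}}(y).\tag{3.3}$$

One value of $a$ works for all $\xi\in\Sigma$, and the $o(1)$ is then uniform. Taking $\rho$ small proves (a).

For (b), we may assume $G(\xi)\ge0$. Letting $n\to\infty$, and then $\rho\downarrow0$ and $a\downarrow h(\xi)$, in (3.3) gives the required upper bound. If $G(\xi)=0$, it also gives the lower bound.

If $G(\xi)>0$, then (a) shows that $u_n\ge0$ in $Q_{2r}$ for small $\rho$ and large $n$. Hence (2.6) applies with any $0<a<\inf_{B_\rho(\xi)}h$, and gives

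$$\liminf_{n\to\infty}\ell_n^\beta u_n(\ell_n\xi,y)\ge R_{a,\Lambda}(y)\inf_{B_\rho(\xi)}G.$$

Let $\rho\downarrow0$ and $a\uparrow h(\xi)$. ∎

## 4. Eigenfunctions in the thickest part

To identify $\nu$ we need a dimension reduction. Reductions of this kind go back to Friedlander and Solomyak [FS] for the Laplacian. For the fractional Laplacian, see [AFM] for the leading order, [DK] for the scale $\Psi$, and [Ch] for thin planar convex domains. We prove the version we need.

For $t\ge0$ and a function $w$ on $\mathbb R$, set

$$T_t(w)=\int\big((t^2+\eta^2)^s-|\eta|^{2s}\big)|\hat w(\eta)|^2\,d\eta,\qquad m(t)=T_t(\varphi).$$

Let $\sigma=\min\{s+\frac12,1\}$.

**Lemma 4.1.** *As $L\to\infty$, the ratio $m(1/L)/\Psi(L)$ has a finite positive limit. Consequently $m(t/L)/m(1/L)\to t^{2\sigma}$ locally uniformly in $t\ge0$. If $w\in L^2(\mathbb R)$ is supported in $[-1,1]$ and $L\ge1$, then*

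$$T_{t/L}(w)\le C(1+t^2)\,m(1/L)\,\|w\|_{H^{s-1}}^2.\tag{4.1}$$

*Proof.* The function $\hat\varphi$ is bounded and continuous, and it is positive on $[-1,1]$. Let $t\downarrow0$.

- If $s<\frac12$, the substitution $\eta=tz$ gives $m(t)\sim t^{1+2s}\hat\varphi(0)^2\int((1+z^2)^s-|z|^{2s})\,dz$.
- If $s=\frac12$, the multiplier is $t^2/(\sqrt{t^2+\eta^2}+|\eta|)$, so $m(t)\sim\hat\varphi(0)^2t^2\log(1/t)$.
- If $s>\frac12$, monotone convergence gives $m(t)\sim st^2\int|\eta|^{2s-2}\hat\varphi^2\,d\eta$.

This proves the first assertion and the pointwise limit. The convergence is locally uniform because $m$ is increasing.

The multiplier is an increasing concave function of $t^2$ that vanishes at $0$. Hence $T_{t/L}\le(1+t^2)T_{1/L}$ and $L^{-2}\le Cm(1/L)$. It remains to bound $T_{1/L}(w)$. For $|\eta|\ge1$, its multiplier is at most $sL^{-2}|\eta|^{2s-2}$. For $|\eta|\le1$, the support condition gives $|\hat w(\eta)|\le C\|w\|_{H^{s-1}}\hat\varphi(\eta)$. These two bounds prove (4.1). ∎

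Let $B$ be the unit ball of $\mathbb R^d$. We consider two cases:

- $\omega=B$ and $0\le V\in C(\overline B)$;
- $\omega=\mathbb R^d$ and $V$ is a positive multiple of $|x|^2$.

Let $\mu_j$ be the eigenvalues of the form

$$\mathcal Q(f)=\int|\kappa|^{2\sigma}|\hat f|^2\,d\kappa+\int_\omega Vf^2\,dx,\qquad f=0\text{ a.e. outside }\omega.$$

In both cases $C_c^\infty(\omega)$ is a form core.

**Proposition 4.2.** *Let $L_n\to\infty$ and $\varepsilon_n=m(1/L_n)$. Let $\Omega_n$ be lenses with profiles $b_n$, and put*

$$V_n(x)=\varepsilon_n^{-1}\Lambda\big(b_n(L_nx)^{-2s}-1\big)\in[0,\infty].$$

*Assume that $V_n\to V$ locally uniformly in $\omega$, that $V_n\to\infty$ pointwise outside $\overline\omega$, and that $V_n\ge c|x|^2-C$. Then*

$$\lambda_j(\Omega_n)=\Lambda+\varepsilon_n(\mu_j+o(1)).$$

*Suppose that $\mu_j$ is simple, with normalized eigenfunction $f$. Let $u_n$ be $L^2$-normalized $j$-th eigenfunctions of $\Omega_n$ with suitable signs, and put $U_n(x,y)=L_n^{d/2}u_n(L_nx,y)$. Then $U_n\to f(x)\varphi(y)$ in $L^2$, and $\iint V_nU_n^2$ is bounded.*

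*Proof.* For $u$ in the form domain of $\Omega_n$, let $U=L_n^{d/2}u(L_nx,y)$, and let $\tilde U$ be its Fourier transform in $x$. Put $\mathcal D(w)=\int(|\eta|^{2s}-\Lambda)|\hat w|^2\,d\eta$. Then

$$\mathcal Q_n(U):=\frac{\mathcal E(u)-\Lambda\|u\|_2^2}{\varepsilon_n}=\frac1{\varepsilon_n}\int\mathcal D(U(x,\cdot))\,dx+\frac1{\varepsilon_n}\int T_{|\kappa|/L_n}(\tilde U(\kappa,\cdot))\,d\kappa.\tag{4.2}$$

*Compactness and lower bound.* Suppose $\|U_n\|_2=1$ and $\mathcal Q_n(U_n)\le C$. Write $U_n=f_n(x)\varphi(y)+Z_n$ with $Z_n(x,\cdot)\perp\varphi$.

By scaling on each cross-section, the first term of (4.2) is at least $\iint V_nU_n^2\ge\int V_nf_n^2$. Since $\Lambda$ is a simple eigenvalue, this term is also at least $c\varepsilon_n^{-1}\|Z_n\|_2^2$. So $Z_n\to0$ in $L^2$.

For fixed $M$, the second term of (4.2) does not increase if $T_{|\kappa|/L_n}$ is replaced by $T_{\min\{|\kappa|,M\}/L_n}$. After this replacement, the contribution of $Z_n$ tends to zero by (4.1). By Lemma 4.1, the second term is therefore at least

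$$\int\min\{|\kappa|,M\}^{2\sigma}|\hat f_n|^2\,d\kappa-o(1).$$

Thus both $|f_n|^2$ and $|\hat f_n|^2$ are tight, and $(f_n)$ is precompact in $L^2$. If $f_n\to f$ along a subsequence, Fatou's lemma and $M\to\infty$ show that $f$ vanishes outside $\omega$ and that $\mathcal Q(f)\le\liminf\mathcal Q_n(U_n)$ along it.

*Upper bound.* Let $f\in C_c^\infty(\omega)$. Put $a_n(x)=b_n(L_nx)$, $\varphi_a(y)=a^{-1/2}\varphi(y/a)$ and

$$U_n(x,y)=f(x)\varphi_{a_n(x)}(y).$$

For large $n$, this depends linearly on $f$, has the same $L^2$ norm as $f$, and vanishes outside the rescaled domain. The first term of (4.2) equals $\int V_nf^2$, which tends to $\int Vf^2$.

The concave functions $a_n$ tend to $1$ locally uniformly in $\omega$, so their gradients tend to $0$ in $L^\infty_{\rm loc}(\omega)$. Since $\varphi\in H^s$ has compact support, $a\mapsto\varphi_a$ is Lipschitz into $H^{s-1}$ near $a=1$. Hence

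$$U_n-f\varphi\to0\quad\text{in }H^1(\mathbb R^d;H^{s-1}(\mathbb R)).$$

By (4.1), the second term of (4.2) equals $\varepsilon_n^{-1}\int m(|\kappa|/L_n)|\hat f|^2+o(1)$. By dominated convergence, $\mathcal Q_n(U_n)\to\mathcal Q(f)$.

*Eigenvalues.* The upper bound and the min–max principle give $\limsup\varepsilon_n^{-1}(\lambda_i(\Omega_n)-\Lambda)\le\mu_i$ for all $i$. By the first part, every subsequence has a further subsequence along which the first $j$ rescaled eigenfunctions converge to orthonormal functions $f^{(i)}\varphi$ with $\mathcal Q(f^{(i)})\le\mu_i$. By induction on $i$, equality holds and $f^{(i)}$ is an eigenfunction for $\mu_i$. All assertions follow. ∎

## 5. Proof of Theorem 1

We use one known result about balls. It is classical for $\sigma=1$. For $\sigma<1$ it follows from the separation of variables in [DKK] and the antisymmetry theorem of [FFTW]; see also [BBDG].

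> **Fact.** In every dimension and for $0<\sigma\le1$, the eigenspace of the second Dirichlet eigenvalue of $(-\Delta)^\sigma$ on the unit ball is spanned by the functions $f_i=x_i\phi(|x|)$, where $\phi>0$ in the ball.

We normalize the $f_i$ in $L^2$.

### 5.1. A dipole with a small monopole

Let $H$ be the Dirichlet operator $(-\Delta)^\sigma$ on $B\subset\mathbb R^d$, with $\sigma$ as in Section 4.

**Lemma 5.1.** *There is a smooth convex function $V_0\ge0$ on $\mathbb R^d$ with the following property. For small $t>0$, the second eigenvalue of $H+tV_0$ is simple. It has a normalized eigenfunction $f^t$ whose potential*

$$G_t(x)=\int_Bf^t(x')|x-x'|^{-\beta}\,dx'$$

*satisfies, for some numbers $\rho_t\to\infty$ and $\gamma_t>0$,*

$$\gamma_tG_t(\rho_t\xi)\to\frac{|\xi-e_1|^2-1}{|\xi|^{\beta+2}}\quad\text{as }t\downarrow0,\tag{5.1}$$

*locally uniformly in $\mathbb R^d\setminus\{0\}$.*

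*Proof.* Let $\mu$ be the second eigenvalue of $H$. The constant $1$ is orthogonal to all $f_i$, so $(H-\mu)z=1$ has an even solution $z$ in the domain of $H$. The function $f_1z$ is odd and nonzero in $L^1(B)$. Choose an odd $\psi\in C_c^\infty(B)$ with

$$\int\psi f_1z>0,\qquad|\psi|\le1,\qquad\|D^2\psi\|\le1,$$

and set

$$V_0=1+2|x|^2-x_1^2+\psi.$$

This function is convex and nonnegative.

By parity, $\psi$ does not contribute to the matrix $\big(\int V_0f_if_j\big)$, and this matrix is diagonal. Its first diagonal entry is strictly the smallest, because $\int x_1^4\phi^2=3\int x_1^2x_i^2\phi^2$ for $i\ne1$. By first-order perturbation theory [Ka], the second eigenvalue $\mu^t$ of $H+tV_0$ is simple for small $t>0$. Moreover $\mu^t=\mu+O(t)$, and with a suitable sign $f^t\to-f_1$ in $L^2$.

Since $\langle f_1,z\rangle=0$, the total mass of $f^t$ is

$$\alpha_t:=\int f^t=\langle f^t,(H-\mu)z\rangle=\langle(\mu^t-\mu-tV_0)f^t,z\rangle=t\int\psi f_1z+o(t).$$

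So $\alpha_t>0$ and $\alpha_t\to0$. The dipole moment $w_t=\int xf^t$ tends to $-we_1$, where $w=\int x_1f_1>0$.

Taylor's formula gives, uniformly for small $t$ and $|x|\ge2$,

$$G_t(x)=\alpha_t|x|^{-\beta}+\beta|x|^{-\beta-2}\,x\cdot w_t+O(|x|^{-\beta-2}).$$

Take $\rho_t=\beta w/(2\alpha_t)$ and $\gamma_t=\rho_t^\beta/\alpha_t$. Then $\gamma_tG_t(\rho_t\xi)\to(|\xi|^2-2\xi_1)|\xi|^{-\beta-2}$, which is (5.1). ∎

### 5.2. Proof of (a) and (b)

**A polytope protruding from the sphere.** Let $P_0\subset\mathbb R^d$ be an open convex polytope containing $0$, whose vertices $v_1=-e_1,v_2,\dots,v_I$ lie on the unit sphere. If $d\ge2$, take $I\ge J$. If $d=1$, take $P_0=(-1,1)$, so that $I=2$.

For $\theta<1$ close to $1$, the caps $\{\xi\in\overline{P_0}:\xi\cdot v_j\ge\theta\}$ are pairwise disjoint. Their bases $\{\xi\in\overline{P_0}:\xi\cdot v_j=\theta\}$ contain no vertex, so they are compact subsets of the open unit ball.

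Let $P$, $C_j$ and $\Sigma_j$ be the images of $P_0$, the caps and the bases under $\xi\mapsto e_1+(1+\delta)\xi$. For small $\delta>0$:

- each $\Sigma_j$ is a compact subset of $B_1(e_1)$;
- each $C_j$ contains a point $\xi_j\in P\setminus\overline{B_1(e_1)}$;
- $P$ contains $0$ and $e_1$.

By (5.1), we can now fix a small $t>0$, with $\rho=\rho_t$, such that $\overline B\subset\rho P$, the sets $\rho\Sigma_j$ and the points $\rho\xi_j$, $\rho e_1$ lie outside $\overline B$, and

$$G_t<0\text{ on }\rho\Sigma_j,\qquad G_t(\rho e_1)<0,\qquad G_t(\rho\xi_j)>0.\tag{5.2}$$

**The domains.** On $\rho P$ define the concave function

$$h(x)=1-\frac{\operatorname{dist}(x,B)}{2\operatorname{diam}(\rho P)}\in[\tfrac12,1].$$

For large $L$ and $\varepsilon=m(1/L)$, let $\Omega_L^0$ be the lens whose profile at $Lx$ equals

$$h(x)-\frac{\varepsilon\,tV_0(x)}{2s\Lambda}\quad\text{for }x\in\rho P,$$

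and equals $0$ otherwise. Choose a smooth, uniformly convex lens $\Omega_L$ with

$$(1-\varepsilon^2)\Omega_L^0\subset\Omega_L\subset\Omega_L^0.$$

For example, mollify the gauge function of $\Omega^0_L$ with a radial kernel, add a small multiple of $|X|^2$, and take the set where the result is less than $1$. As functions of $x$, the two rescaled profiles differ by $O(\varepsilon^2)$ on compact subsets of $\rho P$.

Let $L\to\infty$ along a sequence. Proposition 4.2 applies with $\omega=B$ and $V=tV_0$. It shows that $\lambda_2(\Omega_L)\to\Lambda$ and that $\lambda_2(\Omega_L)$ is simple for large $L$. It also shows that suitably normalized second eigenfunctions satisfy

$$L^du_L(Lx,y)\to f^t(x)\varphi(y)$$

in $L^2$. The supports are uniformly bounded, so the convergence also holds in $L^1$.

Hence Theorem 3.1 applies with $\ell=L$, $S=\overline B$ and $\nu=(\int\varphi)f^t\,dx$. Its function $G$ is a positive multiple of $G_t$. By (5.2), for large $L$,

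$$u_L\le0\text{ on }L\rho\Sigma_j\times\mathbb R,\qquad u_L(L\rho\xi_j,0)>0,\qquad u_L(L\rho e_1,0)<0.$$

The component of $\{u_L>0\}$ containing $(L\rho\xi_j,0)$ projects to a connected subset of $L\rho P$ that avoids $L\rho\Sigma_j$. This projection therefore lies in $L\rho C_j$. Since the caps are disjoint, $u_L$ has at least $I$ positive nodal domains. It also has a negative one. This proves (a) and (b). ∎

### 5.3. Proof of (c)

Take a simple polygonal spiral that leaves the unit disc radially and then winds $J+1$ times around it. Choose it so that, in each turn, it crosses each of the four coordinate half-axes at an interior point of one of its segments. Let $\Omega_\delta$ be the union of the disc and a corridor of half-width $\delta$ along the spiral. For small $\delta$ this is a simply connected Lipschitz domain.

Let $u_\delta$ be an $L^2$-normalized second eigenfunction. The eigenvalues of $\Omega_\delta$ are at most those of the disc, so $\|u_\delta\|_\infty\le C$ by (2.1).

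By compactness, the first two eigenfunctions converge in $L^2$ along a sequence $\delta\to0$. The limits are orthonormal and vanish a.e. outside the disc. Their energies are at most the first and second eigenvalues of the disc, respectively, so they are eigenfunctions of the disc. By the Fact, $u_\delta\to f=(e\cdot X)\phi(|X|)$ for some $e\ne0$. Reflection in the line $e^\perp$ shows that $k*f$ has the sign of $e\cdot X$ outside the closed disc.

Let $X_*$ be one of the crossing points, with $e\cdot X_*>0$. Make the corridor horizontal near $X_*$ and dilate by $1/\delta$. The eigenvalue becomes $O(\delta^{2s})$. We apply Lemma 2.3 with $a=1$ and $r=\rho/\delta$, where $\rho$ is small and fixed.

For all centres $x_0$ within distance $2r$ of the image of $X_*$, the convergence $u_\delta\to f$ gives $g\ge c\delta^{2s}$. On the other hand, $\Psi(r)=o(\delta^{2s})$. So (2.5), applied to $-u_\delta$, gives $u_\delta\ge0$ on all these cross-sections. Then (2.6) gives $u_\delta(X_*)>0$. The signs are reversed when $e\cdot X_*<0$.

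Each turn therefore contains a point where $u_\delta>0$ and a full cross-section on which $u_\delta\le0$, and these alternate along the corridor. Each such cross-section disconnects $\Omega_\delta$. Hence there are at least $J$ positive nodal domains. ∎

## 6. Proof of Theorem 2

Let $h$ be a continuous profile of a lens, equal to $1$ exactly at $0$. Let $u_\ell$ be the ground state of $\Omega_\ell=\{|y|<h(x/\ell)\}$, normalized by $\int u_\ell=1$.

We have $|\eta|^{2s}\le(|\kappa|^2+\eta^2)^s\le|\kappa|^{2s}+|\eta|^{2s}$. Also, for each $a<1$ there is $\rho>0$ with $B_{\rho\ell}\times(-a,a)\subset\Omega_\ell$. Using product test functions, we get $\lambda_1(\Omega_\ell)\to\Lambda$.

In Theorem 3.1 we can thus take $S=\{0\}$, and the only possible limit measure is $\nu=\delta_0$. Therefore, for $\xi\ne0$ with $h(\xi)>0$,

$$\ell^\beta u_\ell(\ell\xi,y)\to\Gamma(\xi,y):=c_{N,s}|\xi|^{-\beta}R_{h(\xi),\Lambda}(y).\tag{6.1}$$

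If $h=\sqrt{(1-q)_+}$ for a positive definite quadratic form $q$, then $\Omega_\ell$ is an ellipsoid. In this case (2.2) gives

$$\Gamma(\xi,0)\asymp\frac{1}{|\xi|^\beta q(\xi)}\qquad\text{for }0<q(\xi)\le\tfrac14,\tag{6.2}$$

with constants independent of $q$.

### 6.1. Proof of (a)

Here $d\ge2$. For large $M$, take

$$q(\xi)=M^2\xi_2^2+\sum_{i\ne2}\xi_i^2,\qquad\theta=M^{-\beta/(\beta+2)}.$$

By (6.2), $\Gamma(\xi,0)\asymp M^\beta$ at both points $\xi=\theta e_1$ and $\xi=e_2/(2M)$. At their midpoint we have $|\xi|\ge\theta/2$ and $\frac1{16}\le q\le\frac14$. So at the midpoint

$$\Gamma(\xi,0)\le C\theta^{-\beta}=C\theta^2M^\beta.$$

Since $\theta\to0$ as $M\to\infty$, it suffices to choose first $M$ and then $\ell$ large. ∎

### 6.2. Proof of (c)

We may assume $-1/(1-s)<p<0$. Suppose that the ground states of all convex polygons are $p$-concave.

Use $h(\xi)=\min\{1-\tau|\xi|,\,2-|\xi|\}_+$ with small $\tau>0$. For $2\tau<t\le\frac12$ we have $h(1+t)=1-t$. By (6.1) and (2.2), the function $\gamma(t)=\Gamma(1+t,1-2t)$ does not depend on $\tau$ in this range, and $\gamma(t)\asymp t^{s-1}$.

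Letting $\ell\to\infty$ and then $\tau\to0$ shows that $\gamma^p$ is convex on $(0,\frac12]$. It tends to $0$ at $0$, so $\gamma(t)^p\le Ct$. But $\gamma(t)^p\asymp t^{(1-s)|p|}$ and $(1-s)|p|<1$. This is a contradiction. ∎

### 6.3. Proof of (b)

In the plane we find the non-convexity at an intermediate scale, where the Gaussian decay near the centre gives way to the polynomial tail (6.1). We first record two estimates at unit scale.

**Lemma 6.1.** *Let $u$ be the ground state of a lens $\Omega$ with profile $b$ and eigenvalue $\lambda\le2\Lambda$. Put*

$$F(x)=\int u(Y)(1+|(x,0)-Y|)^{-\beta}\,dY.$$

*(i) If $b\le a\le1$ on $B_2(x_0)$, then $u(x_0,y)\le CF(x_0)(a^2-y^2)_+^s$.*

*(ii) If $X=(x_0,y)$ has distance at least $\delta$ from $\mathbb R^N\setminus\Omega$, then $u(X)\ge c_\delta F(x_0)$.*

*Proof.* By (2.1), $u\le CF(x_0)$ on $Q_4$.

(i) With $r=2$, equation (2.3) gives $Av\le CF(x_0)$ in $\Omega\cap Q_2$. Also $|A\chi|\le C$. Lemma 2.1 with $\lambda=0$ yields $v\le F(x_0)(C'\chi+C''R_{a,0})$. Evaluate this at $x_0$.

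(ii) For $\rho<\delta$ we have $Au\ge0$ in $B_\rho(X)$. The Poisson kernel of this ball at its centre is $c\rho^{2s}(|Y|^2-\rho^2)^{-s}|Y|^{-N}$. Hence

$$u(X)\ge c\rho^{2s}\int_{|Y|>\rho}u(X+Y)|Y|^{-\beta}\,dY\ge c\rho^{2s}(1-C\rho^N)F(x_0).$$

Choose $\rho$ small. ∎

Now let $N=2$, $s\ge\frac12$ and $b(x)=\sqrt{(1-x^2/\ell^2)_+}$. Write $u=u_\ell$ and let $\lambda$ be its eigenvalue. We let $\ell\to\infty$ along an arbitrary sequence, and write $x\ll x'$ for $x/x'\to0$. Define $L$, $\varepsilon$ and $\Theta$ by

$$\varepsilon=m(1/L)=L^2/\ell^2,\qquad\Theta(x)=\ell^2x^{-\beta-2}.$$

Then $1\ll L\ll\ell$. By Lemma 6.1,

$$u(x,y)\le CF(x)\asymp u(x,0)\qquad\text{for }|x|\le\ell/2.\tag{6.3}$$

**Step 1: the central region.** Proposition 4.2 applies with $\omega=\mathbb R$, $\sigma=1$ and $V=s\Lambda x^2$. So $\lambda=\Lambda+O(L^2/\ell^2)$, and the rescaled $L^2$-normalized ground states $U$ converge in $L^2$ to a Gaussian times $\varphi$. Since $\iint x^2U^2$ is bounded, Cauchy–Schwarz shows that they also converge in $L^1$. In particular,

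$$\int_{\{|x'|>x/2\}}u\to0\qquad\text{whenever }x\gg L.\tag{6.4}$$

For each fixed $j\in\mathbb N$, the mass of $u$ over $\{jL<x<2jL\}$ has a positive limit. By (6.3), $u(x,0)\ge c_j/L$ for some $x$ in this interval. At that point

$$\Theta(x)\le\Theta(L)=L^{-2-2s}/\varepsilon=o(1/L).$$

The last equality holds because $\varepsilon\asymp\Psi(L)$ and $s\ge\frac12$. Letting $j\to\infty$ slowly, we obtain points $\bar x$ with

$$L\ll\bar x\ll\ell,\qquad u(\bar x,0)/\Theta(\bar x)\to\infty.\tag{6.5}$$

**Step 2: intermediate points.** Suppose $L\ll x\ll\ell$. We claim that, for large $\ell$ and a suitable $r\ll x$,

$$c_0\Theta(x)\le u(x,0)\le C_0\Theta(x)+o(1)\max_{|x'-x|\le2r}u(x',0),\tag{6.6}$$

where $c_0$ and $C_0$ depend only on $s$.

Let $a=b(x/2)$ or $a=b(2x)$. Since $x\gg L$, we have $1-\lambda a^{2s}/\Lambda\asymp x^2/\ell^2$. So $R=R_{a,\lambda}$ satisfies

$$R(y)\asymp(\ell/x)^2(a^2-y^2)_+^s,\qquad\|R\|_\infty\Psi(r)\le CL^2/x^2\to0\quad\text{for }r\ge L.\tag{6.7}$$

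For the lower bound, use (2.6) with centre $x$, radius $x/4$ and $a=b(2x)$. By (6.4), $g\ge cx^{-\beta}$, and (6.7) gives $u(x,0)\ge c_0\Theta(x)$.

For the upper bound, use (6.4) to choose $r$ with $L\le r\ll x$ and

$$(x/r)^\beta\int_{\{|x'|>x/2\}}u\to0.$$

Splitting the integral defining $g$ at $|x'|=x/2$ gives $g\le Cx^{-\beta}$. Let $a=b(x/2)$, and let $M$ be the maximum in (6.6). By Lemma 6.1(i), (6.3) and (6.7),

$$u\le W:=CM(x/\ell)^2R\quad\text{in }Q_{2r},\qquad\|W\|_\infty\le CM.$$

Now (2.4) and (6.7) give the upper bound in (6.6).

**Step 3: a steep drop next to a slowly varying tail.** By (6.1) and (6.2), there is $C_1=C_1(s)$ such that

$$\lim_{\ell\to\infty}u(\ell\xi,0)/\Theta(\ell\xi)\le C_1\qquad\text{for each fixed }\xi\in(0,\tfrac12].$$

Fix $C_*>\max\{C_1,2C_0\}$, depending only on $s$. By (6.5) and continuity, there is a first point $x_*>\bar x$ with $u(x_*,0)=C_*\Theta(x_*)$. It satisfies $L\ll x_*\ll\ell$.

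Apply the upper bound in (6.6) at $x_*$. Since $C_*>2C_0$, there are points $x_0$ with

$$|x_0-x_*|\ll x_*,\qquad u(x_0,0)/\Theta(x_*)\to\infty.\tag{6.8}$$

**Step 4: three collinear points.** Choose $x_1\in\{x_*/2,\,3x_*/2\}$ so that $x_*$ lies between $x_0$ and $x_1$. Fix a small $\delta>0$ and put

$$X_0=(x_0,1-\delta),\qquad X_1=(x_1,0).$$

Since $x_*\ll\ell$, the point $X_0$ eventually has distance at least $\delta/2$ from the complement of the ellipse. By Lemma 6.1(ii), (6.3) and (6.8), $u(X_0)/\Theta(x_*)\to\infty$. By the lower bound in (6.6), $u(X_1)\ge c\,\Theta(x_*)$.

By (6.8), the segment $[X_0,X_1]$ meets the line $x=x_*$ at a point $X=(x_*,1-\delta-o(1))$. Lemma 6.1(i) with $a=1$, together with (6.3), gives

$$u(X)\le C\delta^su(x_*,0)=CC_*\delta^s\,\Theta(x_*).$$

Thus $u(X)\le C\delta^s\min\{u(X_0),u(X_1)\}$ for large $\ell$, where $C$ depends only on $s$. Choose $\delta$ with $C\delta^s<1/K$. The sequence $\ell\to\infty$ was arbitrary, so the conclusion holds for all sufficiently large $\ell$. ∎
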